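\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Tr}{\mathrm{Tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{On the optimal constant in Thompson's conjecture on semi-invariants of finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite subgroup of $\GL_n(\C)$. Thompson conjectured that $G$ has a semi-invariant of degree at most $Cn$ for an absolute constant $C$, and Tiep proved this with $C=1184036$. We show that one can take $C=6$, and that the bound $6n$ is attained for every even $n$. This also gives the sharp upper bound for Tian's $\alpha$-invariant of projective space with respect to a finite group.
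\end{abstract}

\section{Introduction}

Let $G$ be a finite subgroup of $\GL_n(\C)$. A \emph{semi-invariant} of $G$ is a homogeneous polynomial of positive degree that spans a one-dimensional $G$-module. Write $d(G)$ for the least degree of a semi-invariant. In \cite{Th}, Thompson proved that $d(G)\le 4n^2$ and conjectured that $d(G)\le Cn$ for an absolute constant $C$. Tiep \cite{Ti} proved the conjecture with $C=1184036$, and we know of no smaller constant in the literature. On the other hand, the binary icosahedral group has $n=2$ and $d(G)=12$, so $C\ge6$. Our main theorem closes this gap.

\begin{theorem}\label{main}
Every finite subgroup $G$ of $\GL_n(\C)$ has a semi-invariant whose degree is divisible by $6$ and is at most $6n$. For every even $n$ there is such a group with $d(G)=6n$.
\end{theorem}

One reason for interest in $d(G)$ is Tian's invariant $\alpha_G(\mathbb P^{n-1})$, introduced in \cite{Tian}. It is at most the log canonical threshold of any $G$-stable effective $\Q$-divisor of degree $n$. A semi-invariant $f$ of degree $d$ provides the divisor $(n/d)\,\mathrm{div}(f)$, whose threshold is at most $d/n$. On $\mathbb P^1$ the invariant is half the length of a shortest orbit. We therefore obtain the following.

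\begin{cor}
For $n\ge2$ and every finite group $G$ of automorphisms of $\mathbb P^{n-1}$, we have $\alpha_G(\mathbb P^{n-1})\le6$. Equality holds for the icosahedral group acting on $\mathbb P^1$.
\end{cor}

Semi-invariants in small dimensions, and for the smallest representations of the sporadic groups, were studied by Cheltsov and Shramov \cite{CS1,CS2} in connection with exceptional quotient singularities. Thompson's work shows that a group of order prime to $7$ has a semi-invariant of degree $6n$; we recall the argument in Lemma~\ref{thompson}. Tiep's proof for arbitrary groups rests on estimates for the characters of symmetric powers. We need such an estimate for only one family of representations.

The divisibility condition in Theorem~\ref{main} is there for the sake of induction. The bound $d(G)\le6n$ does not obviously pass to tensor products, but the following property does.

\begin{defn}
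A subgroup of $\GL_n(\C)$ is \emph{good} if it has a semi-invariant of degree $6m$ for some $m$ with $1\le m\le n$.
\end{defn}

Our use of weight spaces for Weil representations draws on the work of Magaard, R\"ohrle and Testerman \cite{MRT} on irreducible symmetrizations. They restrict a module $W$ to a $p$-local subgroup and take a small subspace $S$ of a weight space for its normal $p$-subgroup. From $S$ they build a small submodule, for the stabilizer of the weight, inside a constituent $V$ of a tensor power of $W$. Frobenius reciprocity then maps the induced module to $V$, and this bounds $\dim V$ if $V$ is irreducible for the finite group.

We use a similar construction to produce invariants. Our small submodule is spanned by an invariant polynomial on $S$, and the task is to show that the trivial submodule of the induced module survives in the symmetric power. We do so by evaluating on $S$, where the conjugates of $S$ contribute little. This works for the usual absolute value (Proposition~\ref{arch}), and also modulo a prime (Proposition~\ref{sylow}). The second version gives an invariant whose degree is the order of a Sylow normalizer. For a quasisimple group this order is nearly always small compared with $6n$. The first version deals with normalizers of extraspecial groups, and with most Weil representations and most of the small exceptions.

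The proof depends on the classification of the finite simple groups and on published character degrees and character tables. We do not determine the maximum of $d(G)$ for odd $n$, nor all groups for which $d(G)=6n$.

\section{Notation}

Throughout, $W$ is a complex vector space of dimension $n\ge1$. For $\Gamma\le\GL(W)$ we write $\overline\Gamma$ for the image of $\Gamma$ in $\mathrm{PGL}(W)$, and we always assume that $\overline\Gamma$ is finite. The semi-invariants of $\Gamma$ depend only on $\overline\Gamma$. Invariants and semi-invariants are understood to be nonzero and homogeneous of positive degree.

For a positive integer $K$ put
\[K^*=\mathrm{lcm}(6,K)/6 .\]
Then $K^*\le K$, and $K^*\le K/2$ if $K$ is even. A group is good as soon as it has a semi-invariant of degree dividing some $K$ with $K^*\le n$.

Let $X$ be a simple group of Lie type over $\mathbb F_q$, where $q=p^f$. We write $\widehat X$ for its simply connected version and $\delta$ for the order of its group of outer diagonal automorphisms. Automorphism groups and Schur multipliers are taken from \cite[\S2.5, \S6.1]{GLS}. Data on individual groups are taken from \cite{Atlas}.

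We recall the \emph{Weil modules}; see \cite{Ge,TZ}.
\begin{enumerate}
\item For $\SL_r(q)$, $r\ge3$, they are the nontrivial constituents of the permutation module on vectors. One is real, of dimension $(q^r-q)/(q-1)$. The others are monomial, of dimension $(q^r-1)/(q-1)$, with nonzero matrix entries of order dividing $q-1$.
\item For $\SU_r(q)$, $r\ge3$, they have dimension at least $(q^r-q)/(q+1)$. They extend to $\GU_r(q)$, with characters
\begin{equation}\label{weil}
g\mapsto\frac{(-1)^r}{q+1}\sum_{c^{q+1}=1}\lambda(c)\,(-q)^{\dim\ker(g-c)},
\end{equation}
where $\lambda$ is a character of the cyclic group of order $q+1$.
\item For $\Sp_{2m}(q)$, $q$ odd, they are the spaces of even and of odd functions in the two oscillator representations, of dimension $(q^m\pm1)/2$. They can be written over the $p$-th cyclotomic field. The outer diagonal automorphism fixes none of them.
\end{enumerate}

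\section{Some elementary lemmas}

\begin{lemma}\label{outer}
Suppose that $G\le\GL(W)$ normalizes a group $\Gamma\le\GL(W)$ that has an invariant of degree $D$. If $G/(G\cap\C^\times\Gamma)$ has a cyclic subgroup of index dividing $t$, then $G$ has a semi-invariant of degree $tD$.
\end{lemma}

\begin{proof}
Let $G_1\le G$ be the preimage of the cyclic subgroup. The space of $\Gamma$-invariants of degree $D$ is $G$-stable, and $\C^\times\Gamma$ acts on it by scalars. So it contains a semi-invariant $f$ of $G_1$. The product of the translates of $f$ over the cosets of $G_1$ is a semi-invariant of $G$, of degree dividing $tD$.
\end{proof}

The next lemma goes back to Thompson \cite{Th}.

\begin{lemma}\label{thompson}
Let $\Gamma\le\SL(W)$, and let $\ell$ be a prime not dividing $|\overline\Gamma|$. Then $\Gamma$ has an invariant of degree $(\ell-1)n$.
\end{lemma}

\begin{proof}
The scalars in $\Gamma$ act trivially in this degree, and the Sylow $\ell$-subgroup of $\Gamma$ is a direct factor consisting of scalars. So we may assume that $\ell\nmid|\Gamma|$. Reduction modulo $\ell$ then preserves the dimensions of spaces of invariants. In characteristic $\ell$ the ideal $(x_1^\ell,\dots,x_n^\ell)$ is $\GL_n$-stable. The quotient by this ideal is one-dimensional in degree $(\ell-1)n$, so $\SL_n$ acts trivially there. Now apply Maschke's theorem.
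\end{proof}

The following is a simple estimate of the kind used in \cite{Ti}.

\begin{lemma}\label{estimate}
Let $\Gamma\le\SL(W)$ have character $\chi$, and suppose that $|\chi(g)|\le n/2$ for all nonscalar $g\in\Gamma$. If $7(7n+1)|\overline\Gamma|\le1.96^n$, then $\Gamma$ has an invariant of degree $6n$.
\end{lemma}

\begin{proof}
Let $h_j$ be the character of the $j$-th symmetric power, so that
\[\sum_jh_j(g)x^j=\exp\Bigl(\sum_{k\ge1}\chi(g^k)x^k/k\Bigr).\]
If $g$ has order $o\ge2$ modulo scalars, then for $0<x<1$ we get
\[|h_{6n}(g)|\,x^{6n}\le(1-x)^{-n/2}(1-x^o)^{-n/(2o)}\le(1-x)^{-n/2}(1-x^2)^{-n/4}.\]
With $x=8/9$ this gives $|h_{6n}(g)|<9^n$. On the other hand,
\[h_{6n}(1)=\frac17\binom{7n}{n}\ge\frac{(7^7/6^6)^n}{7(7n+1)},\]
and $7^7/6^6>9\cdot1.96$. So the sum of $h_{6n}$ over $\overline\Gamma$ is nonzero.
\end{proof}

\begin{lemma}\label{partition}
If $\lambda$ is a self-conjugate partition of $m\ge7$, then the number of standard tableaux of shape $\lambda$ is at least $2^{(m+1)/2}$.
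\end{lemma}

\begin{proof}
For $m=7,8,9$ the smallest such numbers are $20,42,42$. Let $m\ge10$. If $\lambda$ is not a square, we can remove an off-diagonal corner and its mirror image, in either order. If $\lambda$ is a square, then $m\ge16$, and we can remove a staircase of six nodes at the corner in $16$ ways. In both cases the remaining shape is self-conjugate, and the result follows by induction.
\end{proof}

\section{Transfer from weight spaces}

Let $\Gamma$ be a finite group acting on $W$, and let $f$ be an invariant of a subgroup $P$. Frobenius reciprocity gives a homomorphism from the permutation module on the cosets of $P$ to the space of polynomials of degree $\deg f$. The image of the trivial submodule is spanned by the transfer
\[(\Tr f)(w)=\sum_{Pg\in P\backslash\Gamma}f(gw).\]
We give two criteria for this to be nonzero. Fix a $\Gamma$-invariant Hermitian inner product on $W$.

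\begin{prop}\label{arch}
Let $S$ be a nonzero subspace of $W$, with stabilizer $P$ and orthogonal projection $\pi$. Suppose that $\|\pi(gs)\|\le\gamma\|s\|$ for all $s\in S$ and $g\in\Gamma\setminus P$. If $P$ has an invariant of degree $d$ on $S$ and $(|\Gamma:P|-1)\gamma^d<1$, then $\Gamma$ has an invariant of degree $d$ on $W$.
\end{prop}

\begin{proof}
Let $\varphi$ be the invariant on $S$, and choose a unit vector $s\in S$ at which $|\varphi|$ is maximal. In the transfer of $\varphi\circ\pi$, evaluated at $s$, the coset $P$ contributes $\varphi(s)$. Every other coset contributes at most $\gamma^d|\varphi(s)|$ in absolute value.
\end{proof}

In the second criterion, the weight space is that of a Sylow subgroup in a modular reduction. The orbit count is the one that underlies the Brauer homomorphism. For related bounds on invariants in positive characteristic, see \cite{EK}.

\begin{prop}\label{sylow}
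Let $Q$ be a Sylow $\ell$-subgroup of $\Gamma$, with normalizer $N$. Suppose that every irreducible complex representation of $N/Q$ has an invariant of degree $k$. Then $\Gamma$ has an invariant of degree $k|Q|$ on $W$. In particular:
\begin{enumerate}
\item[(a)] $\Gamma$ has an invariant of degree $|N|$;
\item[(b)] if $N/Q$ has exponent $k$ and has an abelian subgroup of index at most $2$, then $\Gamma$ has an invariant of degree $k|Q|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal O$ be the localization of the ring of algebraic integers at a maximal ideal containing $\ell$. Its residue field is algebraically closed. The module $W$ is obtained by extension of scalars from a free $\mathcal O$-module $\Lambda$ on which $\Gamma$ acts. Let $S$ be the fixed space of $Q$ on the reduction of $\Lambda$. Then $S$ is a nonzero module for the $\ell'$-group $N/Q$. It lifts to characteristic zero, so it carries an $N$-invariant $\varphi$ of degree $k$.

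Choose a homogeneous polynomial $F$ on $\Lambda$, with coefficients in $\mathcal O$, whose reduction restricts to $\varphi$ on $S$. Put $f(w)=\prod_{x\in Q}F(xw)$. Then $f$ is $Q$-invariant, and its reduction $f_0$ restricts to $\varphi^{|Q|}$ on $S$.

For $s\in S$, the reduction of $\Tr f$ takes the value $\sum_{Qg}f_0(gs)$ at $s$. Right multiplication by $Q$ permutes the cosets $Qg$ without changing the summands. The nontrivial orbits have length divisible by $\ell$, and the fixed cosets are those contained in $N$. So the value is $|N:Q|\,\varphi(s)^{|Q|}$, which is nonzero for suitable $s$.

For (a), use the product of the translates of a nonzero linear form under $N/Q$. For (b), every irreducible representation of $N/Q$ is monomial, and the sum of the $k$-th powers of the coordinates is invariant.
\end{proof}

We now draw two consequences from Proposition~\ref{arch}.

\begin{cor}\label{lattice}
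Let $F$ be $\Q(\sqrt{-1})$, $\Q(\sqrt{-3})$ or $\Q(\sqrt{-7})$, and let $(w,\mu^2)$ be $(4,\frac12)$, $(6,\frac13)$ or $(2,\frac47)$, respectively. Let $\Gamma$ be a finite subgroup of $\GL_n(F)$. If $w\mid d$ and $\min(4^n,|\overline\Gamma|)\,\mu^d\le1$, then $\Gamma$ has an invariant of degree $d$. In particular, it has an invariant of degree $6n$ if $w\mid6n$.
\end{cor}

\begin{proof}
The ring of integers $\mathfrak o$ of $F$ has $w$ units and covering radius $\mu$. Let $v$ be a shortest nonzero vector of a $\Gamma$-stable $\mathfrak o$-lattice $\Lambda$, and put $S=\C v$. The stabilizer of $S$ acts on $S$ by $w$-th roots of unity, so it has an invariant of degree $d$ there.

Let $u\notin S$ be another shortest vector, and put $c=\langle u,v\rangle/\|v\|^2$. For $a\in\mathfrak o$ we have $\|u-av\|\ge\|u\|$, that is, $|c-a|\ge|c|$. Hence $|c|\le\mu$.

By the parallelogram law, two shortest vectors that are congruent modulo $2\Lambda$ are equal up to sign. This classical argument of Voronoi shows that $S$ has at most $4^n$ conjugates. Now Proposition~\ref{arch} applies. The last assertion holds because $4\mu^6<1$.
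\end{proof}

Next let $W$ be the space of functions on $\mathbb F_p^a$, with its standard orthonormal basis $(e_y)$. Let $R$ be the group generated by the scalars, the translations, and the multiplications by characters. The normalizer of $R$ is $\C^\times\mathcal C$, where $\mathcal C$ is the finite Clifford group; see \cite{Ge,NRS}. For odd $p$ we take $\mathcal C=p^{1+2a}{:}\Sp_{2a}(p)$, written over the $p$-th cyclotomic field. For $p=2$ the group $\mathcal C$ is written over the eighth cyclotomic field. Thus the stabilizer in $\mathcal C$ of $\C e_0$ acts on that line by roots of unity of order dividing $2p$ or $8$, respectively.

There are $\prod_{i=1}^a(p^i+1)$ maximal abelian subgroups $Q$ of $R$, and each decomposes $W$ into $p^a$ orthogonal weight lines. So the $\mathcal C$-orbit of $\C e_0$ consists of at most $p^{a(a+5)/2}$ lines. The projection onto a weight line is an average of $p^a$ unitary elements of $Q$, one from each coset of the scalars, and nonscalar elements of $R$ have trace zero. Taking the trace of a product of two projections, we find that unit vectors $s,s'$ in distinct weight lines satisfy
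\begin{equation}\label{overlap}
|\langle s,s'\rangle|\le p^{-1/2}.
\end{equation}

\begin{cor}\label{clifford}
The group $\mathcal C$ is good.
\end{cor}

\begin{proof}
If $n=2$, then $|\overline{\mathcal C}|=24$, and we use Lemma~\ref{thompson} with $\ell=7$. Otherwise $6n$ is divisible by $2p$, and by $8$ if $p=2$. Since $a(a+5)/2\le3p^a$, Proposition~\ref{arch} applies with $S=\C e_0$ and $d=6n$.
\end{proof}

\section{Preliminary analysis}

We first carry out the usual reduction by Clifford theory; compare \cite{Ti}.

\begin{prop}\label{reduction}
Suppose that $G\le\GL(W)$ is not good, and that $n$ is as small as possible. Then $G$ normalizes an irreducible quasisimple group $H\le\GL(W)$ such that $\overline G$ is almost simple with socle $\overline H$.
\end{prop}

\begin{proof}
We may assume that $G$ contains the scalars. Clearly $n>1$. A semi-invariant on a direct summand gives one on $W$, so $G$ is irreducible.

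Suppose that $G$ permutes transitively the summands of $W=W_1\oplus\dots\oplus W_k$, where $k>1$. The stabilizer of $W_1$ has a semi-invariant on $W_1$ of degree $6m$, with $m\le n/k$. The product of its $k$ translates shows that $G$ is good. So $G$ is primitive.

Now let $W=W_1\otimes\dots\otimes W_k$, where $k>1$ and all factors have dimension greater than $1$. The tensor product of symmetric $d$-linear forms $f_i$ on the $W_i$ is a symmetric $d$-linear form on $W$, and is nonzero if all $f_i$ are.

If $k=2$ and $G$ preserves both factors, take semi-invariants on the $W_i$ of degrees $6m_i$, with $m_i\le\dim W_i$. Raise them to the common degree $6m_1m_2$ and form their tensor product. If instead $G$ permutes the factors transitively, take a semi-invariant of the stabilizer of $W_1$, of degree $6m$ with $m\le\dim W_1$, and form the tensor product of its translates. In both cases $G$ is good, so neither case occurs.

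Let $R/\C^\times$ be a minimal normal subgroup of $\overline G$. By primitivity $W$ is a homogeneous $R$-module, and by the first case above it is irreducible. If $R/\C^\times$ is abelian, then $R$ is conjugate to the group of that name in Section~4, and Corollary~\ref{clifford} shows that $G$ is good. So $R/\C^\times$ is a product of nonabelian simple groups. By the second case above there is only one factor, and we take $H=[R,R]$.
\end{proof}

From now on $G$ normalizes an irreducible quasisimple group $H$, and $\overline G$ is almost simple with socle $X=\overline H$. Put $z=|Z(H)|$, and let $A$ be the image of $G$ in $\Out(X)$. Note that $A$ fixes the character of $W|_H$. The letter $t$ denotes any positive integer such that $A$ has a cyclic subgroup of index dividing $t$. Lemma~\ref{outer} gives our basic criterion:
\begin{equation}\label{criterion}
\text{$G$ is good if $H$ has an invariant of degree dividing $D$ and $(tD)^*\le n$.}
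\end{equation}

\begin{lemma}\label{t}
Let $X$ be of Lie type, and suppose that $A$ involves no triality automorphism of an untwisted group. We may take $t=2\delta$ for the untwisted types $A_m$ with $m\ge2$, $D_m$ and $E_6$, and $t=\delta$ for all other types. If $A$ contains no nontrivial diagonal automorphism, we may replace $\delta$ by $1$.
\end{lemma}

\begin{proof}
Let $A_0$ be the group of diagonal automorphisms in $A$. Then $A$ has a subgroup $A_1\ge A_0$ with $A_1/A_0$ cyclic, where $|A:A_1|\le2$ for the types listed and $A_1=A$ otherwise. A preimage of a generator of $A_1/A_0$ generates a subgroup of $A_1$ of index dividing $|A_0|$.
\end{proof}

\begin{lemma}\label{easy}
The group $G$ is good in each of the following cases.
\begin{enumerate}
\item[(a)] $H$ preserves a nonzero quadratic form on $W$.
\item[(b)] $7\nmid|X|$.
\item[(c)] $X$ is a Suzuki group ${}^2B_2(q)$.
\item[(d)] $z=1$, and $X$ is $\Sp_{2m}(2^f)$, $\mathrm P\Omega^\pm_8(q)$ or ${}^3D_4(q)$.
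\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the form is unique up to a scalar, so it is a semi-invariant of $G$.

In (b) only field automorphisms can contribute a factor $7$ to $|\Out(X)|$. So $\overline G$ has a normal subgroup of order prime to $7$ with cyclic quotient. Apply Lemma~\ref{thompson} to the preimage of this subgroup in $\SL(W)$, and then Lemma~\ref{outer} with $t=1$.

In (c) we have $3\nmid|X|$ and $t=1$, and $H$ has an invariant of degree $2n$ by Lemma~\ref{thompson}.

The simple groups in (d) are strongly real \cite{VG}. By a theorem of Vinroot \cite{Vi}, all irreducible representations of a strongly real finite simple group can be written over $\mathbb R$. So (a) applies.
\end{proof}

\emph{For the rest of the analysis we assume that none of the cases of Lemma~\ref{easy} holds.}

\section{The Lie type case}

Let $\mathcal E$ be the finite set of simple groups that occur in Lemma~\ref{seven} or in Table~\ref{small}. We regard $L_3(2)$ as $L_2(7)$, and $L_4(2)$ as $A_8$. If $X\notin\mathcal E$ is of Lie type, then $H$ is a quotient of $\widehat X$. We begin with the Weil modules.

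\begin{lemma}\label{weilcase}
Suppose that $W$ is a Weil module for $\SL_r(q)$ or $\SU_r(q)$ with $r\ge3$, or for $\Sp_{2m}(q)$ with $m\ge2$ or $p=3$. If $X$ is not $U_3(3)$, $U_3(5)$ or $U_4(3)$, then $G$ is good.
\end{lemma}

\begin{proof}
\emph{Linear groups.} As $W$ is not real, it is monomial. The sum of the $(q-1)$-th powers of the coordinates is an invariant of $H$. With $t=2\delta$ we have $(t(q-1))^*\le(q-1)^2\le n$.

\emph{Symplectic groups.} Here $t=1$ by Lemma~\ref{t}. If $p=3$, apply Corollary~\ref{lattice}. Let $p\ge5$, and write $q^m=p^a$. Then $a\ge2$, and $p^a\ne25$ because $7\nmid|\Sp_4(5)|$. The group $\widehat X$ lies in $\Sp_{2a}(p)\le\mathcal C$, and $W$ is the space of even or of odd functions on $\mathbb F_p^a$.

Let $d$ be the largest multiple of $6p$ with $d\le3(p^a-1)$. Then $d\le6n$. Also $d\ge8a(a+5)$; for $p^a=49$ and $125$ we have $d=126$ and $360$. Consider the $\mathcal C$-invariant polynomial
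\[\Phi(w)=\sum_s\langle w,s\rangle^d,\]
where $s$ runs over the orbit $\mathcal Ce_0$, with one vector taken from each line. We evaluate it at the vector $w=e_y\pm e_{-y}\in W$, where $y\ne0$. The terms $s=e_y$ and $s=e_{-y}$ contribute $2$. By \eqref{overlap}, every other term has absolute value at most $(2/\sqrt p)^d\le p^{-d/16}$. There are fewer than $p^{a(a+5)/2}$ such terms, so $\Phi(w)\ne0$. Hence $\Phi$ restricts to an invariant of $H$ on $W$.

\emph{Unitary groups with $q=2$.} Since $7\mid|X|$, we have $r\ge6$. As $\Out(X)\le S_3$, we may take $t=2$. By \eqref{weil}, the character of $\GU_r(2)$ on $W$ has values in $\Q(\sqrt{-3})$. Its restriction to the diagonal subgroup $3^r$ is multiplicity-free. So $W$ can be written over $\Q(\sqrt{-3})$. Let $d$ be the least multiple of $6$ with $3^{d/2}\ge2^{r^2}$. By Corollary~\ref{lattice}, $H$ has an invariant of degree $d$. Moreover $2d<2.54r^2+12\le2(2^r-2)\le6n$.

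\emph{Unitary groups with $q\ge3$.} Since $7\nmid|U_3(4)|$, we have $q\ge7$ if $r=3$, and $q\ge4$ if $r=4$. Let $\Gamma$ be the intersection of $\SL(W)$ with the image of $\C^\times\times\GU_r(q)$. Then $G$ normalizes $\Gamma$, and $G/(G\cap\C^\times\Gamma)$ is cyclic. By \eqref{weil}, every nonscalar $g\in\Gamma$ satisfies
\[|\chi(g)|/n\le(q^{r-1}+2q-1)/(q^r-q)\le\tfrac12 .\]
Furthermore $|\overline\Gamma|<q^{r^2-1}$ and $n\ge(q^r-q)/(q+1)$. These bounds give the inequality of Lemma~\ref{estimate}. The first cases are $(r,q)=(3,7)$, $(4,4)$ and $(5,3)$, where $n\ge42$, $51$ and $60$. Now apply Lemma~\ref{outer}.
\end{proof}

\begin{lemma}\label{rankone}
If $X=L_2(q)$, then $G$ is good.
\end{lemma}

\begin{proof}
By our assumptions $q$ is odd and $q\ge7$. Either $W$ is a Weil module, with $n\ge(q-1)/2$ and $t=1$, or $n\ge q-1$ and we may take $t=2$.

If $p\ne3$, a Sylow $3$-normalizer in $\SL_2(q)$ has order $D=2(q\pm1)$, which is divisible by $6$. In both cases $tD\le6n$, so Proposition~\ref{sylow}(a) and \eqref{criterion} apply.

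Let $q=3^f$. By Lemma~\ref{weilcase} we may assume that $n\ge q-1$. Put $\epsilon=(-1)^f$. Since $7\mid|X|$, we have $28\mid q-\epsilon$. A Sylow $7$-normalizer is dicyclic of order $2(q-\epsilon)$, so Proposition~\ref{sylow}(b) gives an invariant of degree $q-\epsilon$. If $f$ is even, then $(2(q-1))^*=q-1\le n$. If $f$ is odd, then $\Out(X)$ is cyclic and $(q+1)^*\le n$.
\end{proof}

The remaining groups of Lie type appear in Table~\ref{generic}. In each row let $\ell$ be a primitive prime divisor of $q^e-1$, which exists by Zsigmondy's theorem. A Sylow $\ell$-subgroup of $\widehat X$ is cyclic and its centralizer is a maximal torus. Its normalizer $N$ has the order shown; see \cite[\S25]{MT}. The number $n_0$ is a lower bound for the dimension of a nontrivial irreducible $\C\widehat X$-module that is not a Weil module. It is taken from \cite{TZ} for the classical groups and from \cite{LS} for the others, in some rows in weakened form. We abbreviate
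\[T_\pm=\frac{q^r\mp1}{q\mp1},\qquad M=\frac{q^{r-1}-q^2}{q^2-1}.\]
The groups excluded by the conditions in the first column lie in $\mathcal E$, or are treated elsewhere, or fall under Lemma~\ref{easy}.

\begin{table}[ht]
\small
\[\renewcommand{\arraystretch}{1.35}
\begin{array}{|l|c|l|c|l|}\hline
X&e&|N|&t&n_0\\\hline
L_3(q),\ q\ge8&3&3(q^2+q+1)&2\delta&(q-1)(q^2-1)/\delta\\
L_4(q),\ q\ge4,\ q\ne5&3&3(q^3-1)&2\delta&(q-1)(q^3-1)/(2,q-1)\\
L_r(q),\ r\ge5,\ q^r>64&r&rT_+&2\delta&MT_+\ \ (6292\text{ for }L_6(3))\\\hline
U_3(q),\ q\ge7,\ q\ne8&6&3(q^2-q+1)&\delta&(q-1)(q^2-q+1)/\delta\\
U_4(q),\ q\ge4&6&3(q^3+1)&\delta&(q^2+1)(q^2-q+1)/(2,q-1)\\
U_r(q),\ r\ge5\text{ odd, not }U_5(2),U_5(4)&2r&rT_-&\delta&MT_-\\
U_r(q),\ r\ge6\text{ even, not }U_6(2)&2r-2&(r-1)(q^{r-1}+1)&\delta&\frac{(q^r-1)(q^{r-1}-q)}{(q+1)(q^2-1)}\\\hline
\mathrm{PSp}_{2m}(q),\ q\text{ odd},\ q^m\ge27,\text{ not }\mathrm{PSp}_4(9)&2m&2m(q^m+1)&2^{\dagger}&\frac{(q^m-1)(q^m-q)}{2(q+1)}\\
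\Omega_{2m+1}(q),\ q\text{ odd},\ m\ge3,\text{ not }\Omega_7(3)&2m&2m(q^m+1)&2&q^{2m-2}\\
\mathrm P\Omega_8^\pm(q),\ q\text{ odd}&6&6(q^3+1)(q\pm1)&8^{\ddagger}&q^5\\
\mathrm P\Omega_{2m}^-(q),\ m\ge5&2m&m(q^m+1)&8^{\ddagger}&q^{2m-3}\\
\mathrm P\Omega_{2m}^+(q),\ m\ge5\text{ odd, not }\Omega_{10}^+(2)&m&m(q^m-1)&8^{\ddagger}&q^{2m-3}\\
\mathrm P\Omega_{2m}^+(q),\ m\ge6\text{ even}&2m-2&e(q^{m-1}+1)(q+1)&8^{\ddagger}&q^{2m-3}\\\hline
G_2(q),\ q\ge5&6&6(q^2-q+1)&1&q(q^2-1)\\
{}^2G_2(q),\ q\ge27&6&6(q\pm\sqrt{3q}+1)&1&q(q-1)\\
F_4(q),\ q\ge3&12&12(q^4-q^2+1)&1&q^6(q^2-1)\\
{}^2F_4(q),\ q\ge8&12&\le24q^2&1&q^4\\
E_6(q)&9&9(q^6+q^3+1)&6&q^9(q^2-1)\\
{}^2E_6(q),\ q\ge3&18&9(q^6-q^3+1)&3&q^9(q^2-1)\\
E_7(q)&18&18(q+1)(q^6-q^3+1)&2&q^{15}(q^2-1)\\
E_8(q)&30&30\,\Phi_{30}(q)&1&q^{27}(q^2-1)\\\hline
\end{array}\]
\caption{Sylow normalizers and degree bounds. For $\dagger$, take $t=1$ if $q$ is prime. For $\ddagger$, take $t=2$ if $q$ is prime or even.}\label{generic}
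\end{table}

\begin{prop}\label{lie}
If $X$ is of Lie type and $X\notin\mathcal E$, then $G$ is good.
\end{prop}

\begin{proof}
By Lemmas~\ref{weilcase} and \ref{rankone} we may assume that $X$ occurs in Table~\ref{generic} and that $n\ge n_0$.

The values of $t$ come from Lemma~\ref{t}, with two additional observations. If $X=\mathrm P\Omega_8^+(q)$, then $z=2$ by Lemma~\ref{easy}(d). So $A$ fixes the kernel of $\widehat X\to H$, and involves no triality. If $q$ is prime, then $A$ has order at most $2$ in the symplectic row, and lies in a dihedral group of order $8$ in the even-dimensional orthogonal rows.

By Proposition~\ref{sylow}(a) and \eqref{criterion}, it remains to check that $(t|N|)^*\le n_0$. In the first six rows this follows from the inequalities
\begin{align*}
L_3:&\ \ \delta^2(q^2+q+1)\le(q-1)(q^2-1), & U_3:&\ \ \delta^2\le q-1,\\
L_4:&\ \ \delta\cdot(2,q-1)\le q-1, & U_4:&\ \ \delta(q+1)\le q^2+1,\\
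L_r:&\ \ \delta r\le M, & U_r:&\ \ \delta r\le M .
\end{align*}
Each holds in the stated range. For $L_6(3)$ we have $(t|N|)^*=1456$.

In every other row, $n_0$ has larger degree in $q$ than $|N|$, and in the classical rows the difference of the degrees grows with the rank. The check therefore reduces to the smallest values of the parameters. The closest cases give the following values of $(t|N|)^*$ and $n_0$:
\[\begin{array}{c|ccccc}
X&\mathrm{PSp}_4(7)&\Omega_9(3)&\mathrm P\Omega_8^+(3)&\mathrm P\Omega_8^+(9)&\Omega_{12}^+(2)\\\hline
(t|N|)^*&100&656&224&58400&330\\
n_0&126&729&243&59049&512
\end{array}\]
This proves the proposition.
\end{proof}

\section{The alternating, sporadic and small cases}

\begin{prop}\label{alt}
If $X=A_m$ with $m\ge8$, then $G$ is good.
\end{prop}

\begin{proof}
Here $t=1$. For $b\ge2$ let $\widetilde A_b$ be the preimage of $A_b$ in $\mathrm{Spin}_b$, of order $b!$. Define $D(b)=b!$ for $0\le b\le4$. For $b\ge5$ define
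\[D(b)=\ell(\ell-1)D(b-\ell),\]
where $\ell$ is the largest prime with $\ell\le b$.

We claim that every nonzero $\C\widetilde A_b$-module has an invariant of degree $D(b)$. This is clear for $b\le4$. For $b\ge5$ a Sylow $\ell$-subgroup $Q$ has order $\ell$. Its normalizer $N$ satisfies $|N:Q|=\ell-1$ if $b-\ell\le1$. Otherwise $N/Q$ contains $\widetilde A_{b-\ell}$ with index $\ell-1$. By induction, and by taking products of translates, every irreducible representation of $N/Q$ has an invariant of degree $(\ell-1)D(b-\ell)$. The claim now follows from Proposition~\ref{sylow}.

The values of $D(5),\dots,D(35)$ are
\begin{gather*}
20,\,20,\,42,\,42,\,84,\,252,\,110,\,110,\,156,\,156,\,312,\,936,\,272,\,272,\,342,\,342,\\
684,\,2052,\,506,\,506,\,1012,\,3036,\,12144,\,10120,\,812,\,812,\,930,\,930,\,1860,\,5580,\,22320 .
\end{gather*}
In particular $D(b)\le2^{b+1}$ for $b\le35$. For $b\ge36$ we have $b-\ell\le b/6$ by \cite{Na}. So by induction
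\[D(b)\le b^2\,2^{b/6+1}\le2^{(b-1)/2}.\]
It follows that $D(m)^*\le2^{\lfloor m/2\rfloor-1}$ for all $m\ge8$ except $m=9,10,11,12,16,17$. For these six values, $D(m)^*=14,42,55,55,156,136$.

If $z=1$, then $W$ does not extend to $S_m$, since it is not real. So $n\ge2^{(m-1)/2}$ by Lemma~\ref{partition}. If $z=2$, then $n\ge2^{\lfloor m/2\rfloor-1}$, the dimension of a basic spin module. Thus \eqref{criterion} applies outside the six exceptional values.

For those values we still have $n\ge D(m)^*$ unless $W$ is a basic spin module. For $m\le12$ this is read from \cite{Atlas}. For $m=16,17$ it follows from the bound above when $z=1$, and when $z=2$ from the fact that a non-basic spin module has at least twice the basic dimension \cite{KT}.

A basic spin module is the restriction of a spin or half-spin module of $\mathrm{Spin}_{m-1}$. For $m=9,10,16,17$ it is real, contrary to our assumption. For $m=11,12$ the symmetric square of $W$ contains the natural module $Y=\{x\in\C^m:\sum x_i=0\}$ of $\mathrm{Spin}_{m-1}$. So there is a nonzero equivariant quadratic map $W\to Y$, and the closure of its image contains all isotropic vectors. The cubic $\sum x_i^3$ does not vanish at the isotropic vector $(1,\omega,\omega^2,0,\dots,0)$, where $\omega$ has order $3$. Its pullback is therefore an invariant of $H$ of degree $6$.
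\end{proof}

\begin{lemma}\label{seven}
If $X$ is $A_7$, $L_3(4)$, $U_3(3)$, $U_3(5)$, $U_4(3)$ or $M_{22}$, then $G$ is good.
\end{lemma}

\begin{proof}
In each case $z\mid12$, and a Sylow $7$-normalizer of $X$ is a group $7{:}3$ contained in a subgroup $L_2(7)$. The Schur multiplier of $L_2(7)$ has order $2$, so the Sylow $7$-normalizer of $H$ is $7{:}3\times Z(H)$. By Proposition~\ref{sylow}(b), $H$ has an invariant of degree $7\,\mathrm{lcm}(3,z)$.

The group $\Out(X)$ has a cyclic subgroup of index at most $2$, so we may take $t=2$. If $4\mid z$, then the stabilizer in $\Out(X)$ of the central character is cyclic, and we may take $t=1$. Thus $G$ has a semi-invariant of degree $84$, and is good if $n\ge14$.

Suppose that $7\le n\le13$. By \cite{Atlas}, either $z\mid6$ and $A$ is cyclic, or $H=4_1.L_3(4)$ and $n=8$. In the first case $G$ has a semi-invariant of degree $42$, and is good. We are left with the second case and with $n\le6$.

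If $n=4$, then $H=2.A_7$ and the character field is $\Q(\sqrt{-7})$. An element of order $7$ has the eigenvalue $1$ with multiplicity one, so $W$ can be written over that field. Corollary~\ref{lattice} applies.

If $n=6$ and $X\ne A_7$, then $H$ lies in the complex reflection group $G_{34}$, which has an invariant of degree $6$ \cite{ST}. So $G$ has a semi-invariant of degree $12$.

For the three remaining modules we have $t=1$, and we compute the character $h_d$ of the $d$-th symmetric power from \cite{Atlas}:
\[\begin{array}{l|rrrrrrrr}
\text{element order in }A_7&1&2&3&3&4&5&6&7\\
\text{number of elements}&1&105&70&280&630&504&210&720\\\hline
h_3\text{ for }3.A_7,\ n=6&56&8&2&2&0&1&2&0\\
h_{12}\text{ for }6.A_7,\ n=6&6188&28&5&5&-4&3&1&0
\end{array}\]
\[\begin{array}{l|rrrrrr}
\text{element order in }L_3(4)&1&2&3&4&5&7\\
\text{number of elements}&1&315&2240&3780&8064&5760\\\hline
h_{24}\text{ for }4_1.L_3(4),\ n=8&2629575&455&45&7&0&4
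\end{array}\]
The averages of these three characters are $1$, $4$ and $145$. So $H$ has an invariant of degree $3$, $12$ or $24$, respectively, and $G$ is good.
\end{proof}

Table~\ref{small} contains the remaining groups; the sporadic groups $M_{11}$, $M_{12}$ and $J_3$ have order prime to $7$. It gives a prime $\ell$, the order $\nu$ of a Sylow $\ell$-normalizer in $X$, and a value of $t$. The last column lists the dimensions $n<(tz\nu)^*$ of faithful irreducible modules for the covering groups of $X$. The data are from \cite{Atlas}, supplemented by \cite{TZ} for $L_6(2)$ and by \cite{LS} for the covers of ${}^2E_6(2)$.

\begin{table}[ht]
\small
\[\begin{array}{|l|r|r|c|l||l|r|r|c|l|}\hline
X&\ell&\nu&t&n&X&\ell&\nu&t&n\\\hline
J_1,\ M_{23},\ HS&7&42&1&&HN&19&171&1&\\
McL,\ G_2(3)&7&42&1&&{}^2E_6(2)&19&171&2&\\
J_2&7&42&1&6&Th&19&342&1&\\
\Sp_6(2)&7&42&1&8&Fi_{23}&23&253&1&\\
\Omega_8^+(2)&7&42&2&8&Co_2,\ Co_3&23&253&1&23\\
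M_{24}&7&126&1&&Co_1&23&253&1&24\\
U_6(2)&11&55&2^{\dagger}&21,22&Fi_{24}'&29&406&1&\\
Fi_{22}&13&78&1&&Ru&29&406&1&28\\
Suz,\ G_2(4)&13&78&1&12&L_5(2)&31&155&1&30,124\\
\Omega_7(3)&13&78&1&27&L_6(2)&31&155&1&62\\
F_4(2)&13&156&1&&\Omega_{10}^+(2)&31&155&1&\\
He&17&136&1&51&J_4&37&444&1&\\
L_3(7)&19&57&2&&Ly&37&666&1&\\
U_3(8)&19&57&3&56,57&B&47&1081&1&\\
O'N&19&114&1&&M&71&2485&1&\\\hline
\end{array}\]
\caption{Sporadic and small groups. For $\dagger$, take $t=1$ if $z$ is even; then $|A|\le2$.}\label{small}
\end{table}

\begin{lemma}\label{table}
If $X$ occurs in Table~\ref{small}, then $G$ is good.
\end{lemma}

\begin{proof}
By Proposition~\ref{sylow}(a), $H$ has an invariant of degree $z\nu$. So by \eqref{criterion} only the modules in the last column need attention.

Those for $\Sp_6(2)$, $\Omega_8^+(2)$, $L_5(2)$, $L_6(2)$ and the Conway groups are real. Those for $U_6(2)$ and $U_3(8)$ are Weil modules, covered by Lemma~\ref{weilcase}. In all other cases $t=1$.

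The modules of dimension $12$ for $6.Suz$ and its subgroup $2.G_2(4)$ come from the complex Leech lattice, so they can be written over $\Q(\sqrt{-3})$. The module of dimension $28$ for $2.Ru$ can be written over $\Q(\sqrt{-1})$; see \cite{Atlas}. The characters of degree $51$ of $He$ have field of values $\Q(\sqrt{-7})$. Their Schur index divides $51$, and it is at most $2$ because that field has only two roots of unity \cite{BS}. So the index is $1$. In all these cases Corollary~\ref{lattice} gives an invariant of degree $6n$.

Let $H=3.\Omega_7(3)$ and $n=27$. Let $Q$ be a Sylow $13$-subgroup, with normalizer $N$. Then $N/Q$ is abelian of order $18$. Now $X$ has a subgroup $L_3(3)$, which contains $13{:}3$ and has trivial Schur multiplier. So $N/Q$ has exponent $6$, and Proposition~\ref{sylow}(b) gives an invariant of degree $78\le6n$.

Finally, let $H=2.J_2$ and $n=6$. This is a quaternionic reflection group of rank $3$. It has $315$ root lines, and any two make an angle of at least $\pi/5$ \cite{Co}. Let $S$ be a root line, that is, the $(-1)$-weight space of a reflection. Its stabilizer acts on $S\cong\C^2$ as a finite subgroup of $\SU_2(\C)$. By Klein's classification every such group has an invariant of degree $12$, and hence one of degree $36$. Since $314\cos^{36}(\pi/5)<1$, Proposition~\ref{arch} gives an invariant of $H$ of degree $36$.
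\end{proof}

By the classification of the finite simple groups, Lemmas~\ref{easy}, \ref{seven} and \ref{table} and Propositions~\ref{lie} and \ref{alt} cover every possibility for $X$. They combine to give the following.

\begin{thm}\label{almost}
Suppose that $G\le\GL(W)$ normalizes an irreducible quasisimple group $H$, and that $\overline G$ is almost simple with socle $\overline H$. Then $G$ is good.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion follows from Proposition~\ref{reduction} and Theorem~\ref{almost}.

For the second, let $n=2k$. Let $I\le\SL_2(\C)$ be the binary icosahedral group, and let $Z$ be the group of scalars of order $12k$. Put $G=(IZ)\wr S_k$, acting on $(\C^2)^k$. Suppose that $f$ is a semi-invariant of degree $d<12k$.

The group $Z^k$ acts by distinct characters on the components of distinct multidegrees in degree $d$. So $f$ is multihomogeneous. The action of $S_k$ then forces $f$ to have degree $d/k$ in each of the $k$ pairs of variables. As $I$ is perfect, $f$ is fixed by $I^k$. Hence $I$ has an invariant of degree $d/k<12$, which is impossible. So $d(G)\ge12k=6n$, and equality holds by the first assertion.
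\end{proof}

\end{document}
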